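\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Coro}[Thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\W}[4]{W\!\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\sE}{\mathsf E}
\newcommand{\sK}{\mathsf K}
\newcommand{\sM}{\mathsf M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bx}{\mathbf x}

\title[The $E_8$ spectrum of the dilute $A_3$ model]{Fusion in the dilute $A_3$ model\\ and a proof of its $E_8$ spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The dilute Temperley-Lieb algebra with loop weight $\sqrt2$ carries a lattice model, the dilute $A_3$ model, which remains solvable in a magnetic field. This model is expected to realise Zamolodchikov's prediction that the critical Ising model in a field has eight particles, with masses governed by $E_8$. The existing derivations assume either the form of the Bethe roots or the location of the zeros of the eigenvalues.

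We prove the prediction for this model without any such hypothesis. At every strength of the field the ground state is unique and gapped. As the width of the lattice grows, the low-lying eigenvalues of the transfer matrix converge to products of eight explicit one-particle functions. Every product occurs, with the density of states of free particles, and nothing else occurs. As the field tends to zero, the dispersion relations become relativistic and the mass ratios tend to those of the Perron-Frobenius vector of $E_8$. The proof combines the closure of the fusion hierarchy with a trace formula, and does not use the Bethe ansatz.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Temperley-Lieb algebras and their dilute extension \cite{BSA} are studied largely for the lattice models they carry, and for the field theories these models are expected to approach. Bellet\^ete \cite{Bel} computed fusion rules for both families. He found that, at a root of unity, the irreducible modules to the left of the first critical line fuse like the primary fields in the first row of a minimal model. For loop weight $\sqrt2$ there are three such modules, and their fusion ring is that of the Ising model. This correspondence is algebraic. It leaves open whether a lattice model built on these modules has the spectrum predicted by field theory.

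The most striking such prediction is due to A.~B.~Zamolodchikov \cite{ZamE8}. The critical Ising theory perturbed by a magnetic field should contain exactly eight particles, with masses in the ratios
\begin{equation}\label{eq:ratios}
1:1.618:1.989:2.405:2.956:3.218:3.891:4.783 .
\end{equation}
These are the entries of the Perron-Frobenius vector of the $E_8$ Dynkin diagram. The first is the golden ratio, and it has been observed in neutron scattering \cite{Coldea}. For the nearest-neighbour Ising model, the magnetic exponent $15$ and the scaling of the mass gap are theorems \cite{CGN,CJN}. As far as we know, the ratios \eqref{eq:ratios} have not been proved for any lattice model.

The natural candidate is the dilute $A_3$ model \cite{WNS,Roche}, whose three heights are the three modules above. Warnaar, Nienhuis and Seaton found that it has a solvable elliptic deformation in which the nome $p$ acts as a magnetic field. Two routes from this model to $E_8$ have been followed. The first uses the Bethe ansatz. Bazhanov, Nienhuis and Warnaar \cite{BNW} obtained the $E_8$ thermodynamics from a string hypothesis, which was tested numerically in \cite{GN}. McCoy and Orrick \cite{MO} and Batchelor and Seaton \cite{BS} computed the excitations from conjectured patterns of roots. The second route uses functional relations. Suzuki \cite{Suz} found an $E_8$ system among the fused transfer matrices, and solved it by locating their zeros numerically. Neither route shows that the proposed eigenvalues exist, or that there are no others.

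Our goal is to prove both statements. For every $0<p<1$ we show that the ground state is unique and gapped, with an explicit free energy (theorem \ref{thm:ground}). Every low-lying eigenvalue, divided by that of the ground state, is asymptotic to a product of translates of eight functions $r_1,\dots,r_8$ (theorem \ref{thm:complete}). All such products occur, and we count the corresponding states (theorem \ref{thm:exist}). The ratios \eqref{eq:ratios} follow as $p\to0$ (corollary \ref{coro:masses}). The formulas are those conjectured in the works above; the contribution here is their proof.

We never construct an excited state. We first show that the inversion relation holds for \emph{all} eigenvalues up to an exponentially small error, which identifies the ground state for arbitrary imaginary inhomogeneities. Fusion then gives an exact integral equation for this one state. Finally, exchanging the two directions of the torus turns the inhomogeneities into test functions on the spectrum of the homogeneous chain. The exchange of directions is the idea behind the thermodynamic Bethe ansatz \cite{ZamTBA}, and the link between finite-size corrections and particles goes back to L\"uscher \cite{Lus}. We use these ideas in reverse, to recover the spectrum from the ground state.

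Section \ref{sec:model} presents the model and the results we quote, of which the only deep one is the closure of the fusion hierarchy, due to Zhou, Pearce and Grimm \cite{ZPG}. The ground state is identified in section \ref{sec:ground}. The $E_8$ relations and the integral equation are derived in section \ref{sec:fusion}. The trace formula and the main theorems are in section \ref{sec:spectrum}. A computation at infinite field is deferred to appendix \ref{sec:ordered}.

\section{The dilute $A_3$ model}\label{sec:model}

\emph{The weights and their local relations are taken from \cite{WNS,WPSN}, and the fusion hierarchy from \cite{ZPG}. They are not proved here.}

\subsection{Weights and transfer matrices}

Fix $0<p<1$ and write $p=e^{-\pi\Theta/32}$. With the standard Jacobi theta functions, put
\[
[u]=\vartheta_1(\pi u/32,p),\qquad [u]_4=\vartheta_4(\pi u/32,p).
\]
In these units the quasi-periods are $32$ and $i\Theta$, and the crossing parameter $\lambda=5\pi/16$ equals $10$.

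Each vertex of the square lattice carries a height in $\{1,2,3\}$, and neighbouring heights differ by at most one. Let $S_a=(-1)^a[40a]/[20a]_4$, which is positive for $a=1,2,3$ and zero for $a=0,4$. For $\epsilon=\pm1$ the face weights are
\begin{subequations}\label{eq:weights}
\begin{align}
\W{a+\epsilon}{a}{a}{a-\epsilon}&=\rho(u):=\frac{[20-u][30-u]}{[20][30]},\\
\W{a+\epsilon}{a}{a}{a}&=\frac{[30-u][20\epsilon a+10-u]_4}{[30][20\epsilon a+10]_4},\\
\W{a}{a}{a+\epsilon}{a}&=\Big(\frac{S_{a+\epsilon}}{S_a}\Big)^{1/2}\frac{[u][20\epsilon a-20+u]_4}{[30][20\epsilon a+10]_4},\label{w3}\\
\W{a}{a+\epsilon}{a}{a+\epsilon}&=\frac{\big([20\epsilon a+30]_4[20\epsilon a-10]_4\big)^{1/2}}{[20\epsilon a+10]_4}\,\frac{[u][30-u]}{[20][30]},\label{w4}\\
\W{a}{a-\epsilon}{a+\epsilon}{a}&=-\frac{(S_{a-1}S_{a+1})^{1/2}}{S_a}\,\frac{[u][10-u]}{[20][30]},\label{w5}\\
\W{a}{a+\epsilon}{a+\epsilon}{a}&=\frac{[30-u][40\epsilon a+20+u]}{[30][40\epsilon a+20]}+\frac{S_{a+\epsilon}}{S_a}\frac{[u][40\epsilon a-10+u]}{[30][40\epsilon a+20]},\label{w6}\\
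\W{a}{a}{a}{a}&=\frac{[60-u][30+u]}{[60][30]}-\sum_{\epsilon}\frac{S_{a+\epsilon}}{S_a}\frac{[20\epsilon a-50]_4}{[20\epsilon a+10]_4}\frac{[u][30-u]}{[60][30]}.\label{w7}
\end{align}
\end{subequations}
The remaining weights are fixed by invariance under reflection in both diagonals of the face.

The face operator $X_s(u)$ acts on paths of heights at their vertex $s$. It sends $(d,a,b)$ to $\sum_c\W dcab(u)\,(d,c,b)$, and is real symmetric for real $u$. At $p=0$ it represents an element of the dilute Temperley-Lieb algebra with loop weight $\sqrt2$. For every $p$,
\begin{gather}
X_s(0)=1,\qquad X_s(u)X_s(-u)=\rho(u)\rho(-u),\label{eq:inv}\\
X_{s+1}(u)X_s(u+v)X_{s+1}(v)=X_s(v)X_{s+1}(u+v)X_s(u),\label{eq:ybe}\\
\W dcab(30-u)=\Big(\frac{S_aS_c}{S_bS_d}\Big)^{1/2}\W cbda(u).\label{eq:cross}
\end{gather}

Given real inhomogeneities $\xi_1,\dots,\xi_N$, the transfer matrix acts on periodic paths of length $N$ by
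\[
T(u)_{a',a}=\prod_{s=1}^N\W{a'_s}{a'_{s+1}}{a_s}{a_{s+1}}(u-i\xi_s).
\]
The chain is \emph{homogeneous} if all $\xi_s$ vanish. In that case $T(0)$ is the translation by one site, and $u=15$ is the isotropic point. The matrices $T(u)$ commute by \eqref{eq:ybe}, and $T(u)^\dagger=T(30-\bar u)$ by \eqref{eq:cross}. They therefore have a common orthonormal eigenbasis. An \emph{eigenvalue} always means the entire function $\Lambda(u)$ attached to a vector of this basis, and eigenvalues are counted with multiplicity.

Shifting $u$ by $32$ multiplies $\W dcab$ by $(-1)^{a+b+c+d}$. Shifting it by $i\Theta$ multiplies the same weight by the multiplier of $[u][30-u]$ times $e^{5\pi i(b^2+d^2-a^2-c^2)/8}$. The height-dependent factors cancel along a row. Hence $\Lambda(u)/\prod_s[u-i\xi_s][30-u+i\xi_s]$ is elliptic.

\subsection{The fusion hierarchy}

We use the centred variable $v=u-15$. Put $\{j\}(v)=[j+v][j-v]$. These functions satisfy
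\begin{equation}\label{eq:shift}
\{j\}(v+k)\,\{j\}(v-k)=\{j+k\}(v)\,\{j-k\}(v),\qquad \{-j\}=\{j\}=\{j+32\}.
\end{equation}
It follows that the function
\[
g=\frac{\{5\}\{9\}\{13\}}{[20][30]\,\{7\}\{11\}}
\]
satisfies
\begin{equation}\label{eq:g}
g(v-15)g(v+15)=\rho(v)\rho(-v),\qquad \frac{g(v-10)g(v+10)}{g(v)}=\frac{\{7\}(v)}{[20][30]}.
\end{equation}
For an eigenvalue $\Lambda$, define the elliptic function $\tau(v)=\Lambda(v+15)/\prod_sg(v-i\xi_s)$.

\begin{Prop}[Closure of fusion \cite{ZPG}]\label{prop:closure}
Let $h_{-2}=h_{-1}=0$, $h_0=1$ and, for $m\ge0$,
\begin{equation}\label{eq:hier}
h_{m+1}(v)=\tau(v+10m)h_m(v-10)-\tau(v+10m-10)h_{m-1}(v-20)+h_{m-2}(v-30).
\end{equation}
Then $h_6=h_7=0$.
\end{Prop}

Up to a scalar, $h_m$ is the eigenvalue of the symmetric fusion of $m$ rows. The recursion is the $su(3)$ hierarchy of \cite{ZPG}, in which the antisymmetric fusion of two rows is again a single row. By \eqref{eq:g}, dividing by $g$ turns its scalar coefficients into $1$. The vanishing is the closure of the dilute $A_L$ hierarchy at levels $2L$ and $2L+1$, for $L=3$. Fusion acts on the rows only, so the inhomogeneities enter only through these scalars; see also \cite{MP} for $p=0$. For an empty chain, $\tau$ is an eigenvalue of the adjacency matrix of the heights, and the proposition is an identity in the Ising fusion ring.

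\subsection{The eight functions}\label{sec:eight}

Let $\Sigma$ be the cylinder $\{|\re v|\le15\}/i\Theta\mathbb Z$, and let $\cG$ be its Green function, normalised by $\cG(v,z)\sim-\log|v-z|$. Put
\[
\phi(v)=\frac{\vartheta_1(\pi v/60,p^{8/15})}{\vartheta_2(\pi v/60,p^{8/15})},\qquad \langle j\rangle(v)=\phi(j+v)\phi(j-v).
\]
We have $\phi(v+30)=-1/\phi(v)$, $\phi(v+i\Theta)=-\phi(v)$ and $\cG(v,0)=-\log|\phi(v)|$. The functions $\langle j\rangle$ obey the product rule in \eqref{eq:shift}, together with
\[
\langle-j\rangle=\langle j\rangle,\qquad \langle j+30\rangle=\langle j\rangle^{-1},\qquad \langle15\rangle=1.
\]
For $0\le j<15$, the function $\langle j\rangle$ is holomorphic on $\Sigma$, has modulus one on its boundary, vanishes exactly at $\pm j$, and is non-negative on the imaginary axis.

Label the $E_8$ diagram so that $1,2,\dots,7$ form a chain and $8$ is joined to $5$. Write $a\sim b$ for its edges and $I$ for its adjacency matrix. Define $r_a=\prod_{j\in\cJ_a}\langle j\rangle$, where
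\begin{align*}
\cJ_1&=\{4,14\},&\cJ_2&=\{3,5,13\},&\cJ_3&=\{2,4,6,12\},&\cJ_4&=\{1,3,5,7,11\},\\
\cJ_5&=\{0,2,4,6,8,10\},&\cJ_6&=\{1,3,7,9\},&\cJ_7&=\{2,8\},&\cJ_8&=\{1,5,9\}.
\end{align*}
Thus $r_a$ has $2n_a$ zeros in $\Sigma$, where $n_a=|\cJ_a|$. With the notation $f^\pm(v)=f(v\pm1)$, the product rule gives
\begin{equation}\label{eq:r}
r_a^+r_a^-=\prod_{b\sim a}r_b .
\end{equation}
Let $q<1$ be the maximum of all the $|r_a|$ on $|\re v|\le14$.

The \emph{momentum} $P_a(\theta)$ is defined by $e^{iP_a(\theta)}=r_a(-15-i\theta)$. Its derivative is the inward normal derivative of a sum of Green functions, so it is positive. By the argument principle, $P_a$ increases by $2\pi n_a$ over a period. Let $\Omega=\{1,\dots,8\}\times\mathbb R/\Theta\mathbb Z$, and let $\mu$ be the measure on $\Omega$ with density $P_a'(\theta)/2\pi$. For $\bx=((a_1,\theta_1),\dots,(a_k,\theta_k))\in\Omega^k$ put
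\[
r_\bx(v)=\prod_{l=1}^kr_{a_l}(v-i\theta_l),\qquad \cE_k=\{r_\bx:\bx\in\Omega^k\},\qquad \cE=\bigcup_{k\ge0}\cE_k .
\]
The indicator vectors of the sets $\cJ_a$ are linearly independent. The zeros of $r_\bx$ therefore determine $\bx$ up to order, and the compact sets $\cE_k$ are disjoint.

Since $\det I=1$, there are unique Laurent monomials $\gamma_a$ in $r_1,\dots,r_8$ such that $\prod_{b\sim a}\gamma_b=r_a^{-1}$. By \eqref{eq:r} they also satisfy $\gamma_a^+\gamma_a^-=r_a^{-1}$. In particular $\gamma_1=r_4/(r_2r_8)$, and we set
\begin{equation}\label{eq:kappa}
\kappa=g\gamma_1=\frac{1}{[20][30]}\,\frac{\{5\}\{9\}\{13\}}{\{7\}\{11\}}\,\frac{\langle7\rangle\langle11\rangle}{\langle5\rangle\langle9\rangle\langle13\rangle}.
\end{equation}
The zeros and poles of the two factors cancel in $|\re v|<17$, so $\kappa$ is holomorphic and non-zero there. It is even, and positive on $[-15,15]$. It also satisfies $\kappa(v-15)\kappa(v+15)=\rho(v)\rho(-v)$, so that $\kappa(\pm15)=1$.

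The \emph{normalised eigenvalue}
\[
t(v)=\Lambda(v+15)\Big/\prod_{s=1}^N\kappa(v-i\xi_s)
\]
is holomorphic on a neighbourhood of $\Sigma$, and $t(-\bar v)=\overline{t(v)}$. From now on eigenvalues are normalised, and their zeros are counted in $\Sigma$.

\section{The ground state}\label{sec:ground}

In what follows $C$, $\delta$ and $N_0$ are positive constants that may change from line to line. They do not depend on $N$ or on the inhomogeneities.

\subsection{The inversion relation}

The inversion relation is normally assumed for the largest eigenvalues \cite{Bax}. We show that it holds for all of them.

\begin{Prop}\label{prop:inversion}
Let $\sigma=\min(1/2,\Theta)$. Every eigenvalue satisfies
\[
|t(u-15)\,t(u+15)-1|\le Ce^{-\delta N}\qquad\text{for }|\re u|\le\sigma/2 .
\]
For any $\Theta_0$, the constants can be chosen uniformly for $0<\Theta\le\Theta_0$.
\end{Prop}

\begin{proof}
Let $\Phi(u)=\prod_s\rho(u-i\xi_s)\rho(i\xi_s-u)$ and
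\[
\omega(u)=t(u-15)t(u+15)=\Lambda(u)\Lambda(u+30)/\Phi(u).
\]
We bound $\omega$ on the lines $\re u=\pm\sigma$, and then show that $\omega-1$ has $N$ zeros between them.

On open paths with $N+2$ steps, consider the two-row operator
\[
\sM(u_1,u_2)=\prod_{s=N}^{1}X_s(u_2-i\xi_s)X_{s+1}(u_1-i\xi_s),
\]
where the factor $s=1$ is on the right. Take $u_1=-\sigma+i\theta$ and $u_2=\sigma+i\theta$. Equation \eqref{eq:ybe} gives $X_{N+1}(2\sigma)\sM(u_1,u_2)=\sM(u_2,u_1)X_1(2\sigma)$. Since $u_2=-\bar u_1$, equation \eqref{eq:inv} gives $\sM(u_1,u_2)^\dagger\sM(u_2,u_1)=|\Phi(u_1)|^2$. Hence
\begin{equation}\label{eq:unitary}
\sM(u_1,u_2)^\dagger X_{N+1}(2\sigma)\sM(u_1,u_2)=|\Phi(u_1)|^2X_1(2\sigma).
\end{equation}
The symmetric matrix $X(u)$ is the identity at $u=0$, and by \eqref{eq:inv} it is invertible for $0\le u<2$. So $X(2\sigma)$ is positive definite. Let $K$ be its condition number, which does not depend on $N$. By lemma \ref{lem:ordered}, $K$ stays bounded as $\Theta\to0$. Equation \eqref{eq:unitary} now gives $\|\sM(u_1,u_2)\|\le K^{1/2}|\Phi(u_1)|$.

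The product $T(u_2)T(u_1)$ is a sum of $17$ blocks of $\sM(u_1,u_2)$, one for each choice of the three heights on the seam. Moreover
\[
|\Lambda(u_2)|=|\Lambda(u_1+30)|,\qquad |\Lambda(u_1)|=|\Lambda(u_2+30)|,\qquad |\Phi(u_1)|=|\Phi(u_2)|.
\]
Therefore $|\omega|\le17K^{1/2}$ on both lines.

At $u=i\xi_s$ one face of the row is the identity. Then $T(u)$ is the translation times $N-1$ face operators with imaginary arguments, and $T(u)T(u)^\dagger=\Phi(u)$ by \eqref{eq:inv}. Thus $\omega(i\xi_s)=1$.

Suppose that the $\xi_s$ are distinct modulo $\Theta$, and let $\cG_\sigma$ be the Green function of the cylinder $|\re u|\le\sigma$. The maximum principle gives
\[
\log|\omega(u)-1|\le\log(1+17K^{1/2})-\sum_s\cG_\sigma(u,i\xi_s).
\]
For $|\re u|\le\sigma/2$, each term of the sum has a positive lower bound depending only on $\sigma/\Theta$. This ratio stays in a compact subset of $(0,\infty)$. The result is a bound on the norm of a normal matrix, so it extends by continuity to all inhomogeneities.
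\end{proof}

On the boundary of $\Sigma$ the proposition says that $|t|^2=1+O(e^{-\delta N})$. For $N\ge N_0$ it also shows that $t$ has no zero within $\sigma/2$ of the boundary. Hence
\begin{equation}\label{eq:green}
\log|t(v)|=-\sum_{z:\,t(z)=0}\cG(v,z)+O(e^{-\delta N}),\qquad v\in\Sigma .
\end{equation}
Each zero lowers $\log|t|$ on the imaginary axis by at least a fixed amount. So, for real $\eta$, a lower bound on $|t(i\eta)|$ gives an upper bound on the number of zeros. This number is an integer measure of the energy. We call a family of eigenvalues \emph{low-lying} if it stays bounded.

\subsection{The eigenvalue without zeros}

\begin{Thm}\label{thm:ground}
For $N\ge N_0$, exactly one eigenvalue has no zero. It satisfies $t=1+O(e^{-\delta N})$ on $\Sigma$. Every other eigenvalue satisfies $|t|\le1-\delta$ on the imaginary axis.
\end{Thm}

\begin{proof}
The eigenvalues vary continuously with $\Theta$ and the $\xi_s$, as an unordered family. By the uniformity in proposition \ref{prop:inversion}, no zero crosses the boundary of $\Sigma$ while we send the $\xi_s$, and then $\Theta$, to zero. The numbers of zeros can therefore be computed in this limit.

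Since $t(-\bar v)=\overline{t(v)}$, the number of zeros of $t$ is twice the absolute value of its winding number along $\re v=-15$. The function $\kappa(v)e^{\pi v^2/16\Theta}$ is periodic, even and without zeros, so its winding number is zero. We may thus replace $t$ by $\Lambda(u)e^{\pi N(u-15)^2/16\Theta}$ on the line $\re u=0$.

Put $u=\Theta z$ and $w=e^{-\pi z/16}$. After removing a constant, the Gaussian factor tends to $w^{30N}$. By lemma \ref{lem:ordered}, $w^{30N}T(\Theta z)$ tends to the translation times the diagonal matrix $w^{H(a)}$, where
\[
H(a)=\sum_sH(a_{s-1},a_s,a_{s+1}).
\]
As $z$ runs from $0$ to $i$, $w^{32}$ winds once. The numbers of zeros are therefore the integers $H(a)/16$, one for each periodic path $a$. Only the constant path of height $1$ has $H(a)=0$. This proves the first assertion, and the last follows from \eqref{eq:green}.

For the eigenvalue without zeros, \eqref{eq:green} and proposition \ref{prop:inversion} give $\log|t|=O(e^{-\delta N})$ on $|\re v|\le15+\sigma/2$. Since $t(0)$ is real, $t=\pm1+O(e^{-\delta N})$ on $\Sigma$, with a sign independent of the $\xi_s$. For the homogeneous chain, $t(-15)$ is an eigenvalue of the translation, hence an $N$th root of unity. It is continuous in $\Theta$ and tends to $1$ as $\Theta\to0$. So it equals $1$, and the sign is positive.
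\end{proof}

We call this eigenvalue the \emph{ground state}. The theorem shows that $\kappa(0)$ is the partition function per face of the isotropic model.

\section{Fusion and the $E_8$ relations}\label{sec:fusion}

\subsection{The functional relations}

The system below is the one found by Suzuki \cite{Suz}. It also reflects the fact that the cluster algebra of the Grassmannian of $3$-planes in $\mathbb C^8$ has type $E_8$ \cite{Scott}. We derive it directly from proposition \ref{prop:closure}.

In this subsection a subscript on a sans-serif letter denotes a shift of the argument, and is read modulo $32$. Put
\begin{equation}\label{eq:a}
\sA_k=\tau(v+k),\qquad \sB_0=\sA_6\sA_{-6}-\sA_{16},\qquad \sC_0=\sA_1\sA_{-1}-1 .
\end{equation}

\begin{Lem}\label{lem:basic}
There is a function $\sD$ such that
\begin{align}
\sA_0\sB_{\pm14}&=\sB_{\mp12}+\sC_{\pm9},\label{eq:b}\\
\sA_{\pm5}\sB_{\mp3}&=\sD_0+\sA_{\mp9}.\label{eq:c}
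\end{align}
\end{Lem}

\begin{proof}
We first show that $h_5=1$. For $j=0,1,2$, the sequences $x_n=h_{n-j}(v+10(n+j-1))$ all solve
\[
x_{n+1}=\tau(v+20n)x_n-\tau(v+20n-10)x_{n-1}+x_{n-2},\qquad n\ge2 .
\]
The determinant of their values at three consecutive indices is constant. It is triangular at $n=0,1,2$ and, because $h_6=h_7=0$, also at $n=5,6,7$. This gives
\[
h_5(v+40)h_5(v+60)h_5(v+80)=1.
\]
So $h_5$ has period $60$ as well as $32$. It therefore has period $4$, and $h_5^3=1$.

Expanding \eqref{eq:hier} writes $h_m(v)$ as a sum over tilings of $m$ points, spaced by $20$ and centred at $v$, by tiles of length $1$, $2$ and $3$. These tiles have weights $\tau$, $-\tau$ and $1$, with $\tau$ evaluated at the centre of the tile. This description is invariant under reversal, and $\tau(-\bar v)=\overline{\tau(v)}$. Thus $h_5$ is real on the imaginary axis, and $h_5=1$.

The cases $m=6$ and $m=5$ of \eqref{eq:hier} now give $h_4=\sA_{16}$ and $h_3=\sB_0$, while $h_2=\sB_{16}$ by definition. Up to shifts, the cases $m=4$ and $m=2$ are then the two relations \eqref{eq:b}. The case $m=3$ reads $\sA_5\sB_{-3}-\sA_{-9}=\sA_{-5}\sB_3-\sA_9$, which is \eqref{eq:c}.
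\end{proof}

Define the continuants $\sK^0=1$, $\sK^1=\sA$ and $\sK^{j+1}_0=\sA_{\pm j}\sK^j_{\mp1}-\sK^{j-1}_{\mp2}$, where the superscript is an index. Then $\sK^2=\sC$, and the classical identity for continuants is
\begin{equation}\label{eq:cont}
\sK^j_1\sK^j_{-1}=1+\sK^{j-1}_0\sK^{j+1}_0 .
\end{equation}
Finally put $\sE_0=\sB_1\sB_{-1}-1$.

\begin{Prop}\label{prop:E8}
The functions $(\tau_1,\dots,\tau_8)=(\sA,\sK^2,\sK^3,\sK^4,\sK^5,\sE,\sB,\sD)$ satisfy
\[
\tau_a^+\tau_a^-=1+\prod_{b\sim a}\tau_b .
\]
\end{Prop}

\begin{proof}
We use only shifts of \eqref{eq:a}--\eqref{eq:c}. These relations are invariant under changing the sign of all subscripts, so the same is true of their consequences.

By \eqref{eq:b}, $\sC_{-1}=\sA_{-10}\sB_4-\sB_{10}$. By \eqref{eq:c}, $\sA_{12}\sB_4-\sA_2\sB_{10}=\sA_{-2}-\sA_{16}$. Hence
\begin{align*}
\sK^3_0&=\sA_2\sC_{-1}-\sA_{-2}=(\sB_{-4}+\sA_{12})\sB_4-\sA_2\sB_{10}-\sA_{-2}=\sB_{-4}\sB_4-\sA_{16},\\
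\sK^4_1&=\sA_4\sK^3_0-\sC_{-1}=(\sD_{-1}+\sA_{-10})\sB_4-(\sB_{10}+\sA_{-6})-\sC_{-1}=\sD_{-1}\sB_4-\sA_{-6}.
\end{align*}
We also have
\begin{align*}
\sA_{-10}\sD_1&=\sA_{-10}(\sA_{-4}\sB_4-\sA_{10})=\sA_{-4}(\sC_{-1}+\sB_{10})-\sB_{16}-\sA_0=\sK^3_{-2}+\sC_5,\\
\sA_5\sD_{-2}&=\sA_5(\sA_{-7}\sB_1-\sA_7)=(\sB_{-1}+\sA_{15})\sB_1-\sC_6-1=\sE_0+\sB_{-5}.
\end{align*}
These four identities give
\begin{align*}
\sK^5_0&=\sA_4(\sD_1\sB_{-4}-\sA_6)-\sK^3_{-2}\\
&=\sD_1(\sD_{-1}+\sA_{-10})-\sC_5-1-\sK^3_{-2}=\sD_1\sD_{-1}-1,\\
\sB_2\sE_{-1}-\sB_{-2}&=\sB_2(\sA_{-6}\sD_1-\sB_4)-\sB_{-2}\\
&=(\sD_{-1}+\sA_8)\sD_1-\sB_2\sB_4-\sB_{-2}=\sD_1\sD_{-1}-1,\\
\sK^6_0&=\sA_5(\sD_0\sD_{-2}-1)-(\sD_0\sB_{-5}-\sA_5)=\sD_0\sE_0 .
\end{align*}
The relations for $a\le5$ follow from \eqref{eq:cont} and the value of $\sK^6$. The relation for $a=8$ is the value of $\sK^5$, and the one for $a=7$ is the definition of $\sE$. Finally, $\sB_2\sE_{-1}-\sB_{-2}$ is the third continuant of $\sB$, and it equals $\sK^5_0$. The identity \eqref{eq:cont} for $\sB$ then gives the relation for $a=6$.
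\end{proof}

\subsection{The ground state of an inhomogeneous chain}

The matrix $I$ has norm $2\cos(\pi/30)<2$. We can therefore define an even, smooth, symmetric matrix kernel on $\mathbb R/\Theta\mathbb Z$ by
\[
G(\theta)=\frac1\Theta\sum_{k\in(2\pi/\Theta)\mathbb Z}e^{ik\theta}(2\cosh k-I)^{-1}.
\]

\begin{Lem}\label{lem:kernel}
We have $G_{1a}=P_a'/2\pi$.
\end{Lem}

\begin{proof}
Let $F_a(v)=-\frac1{2\pi}(\log r_a)'(v-15)$. By \eqref{eq:r}, $F^++F^-=IF$. In $|\re v|\le1$ the only singularities of $F$ are those of $F_1$, with polar part $\frac1{2\pi}\big(\frac1{1-v}+\frac1{1+v}\big)$. Taking boundary values from inside this strip gives, as distributions,
\[
F_a(1-0+i\theta)+F_a(-1+0+i\theta)-(IF)_a(i\theta)=\delta_{a,1}\,\delta_0(\theta),
\]
where $\delta_0$ is the Dirac mass. Comparing Fourier coefficients gives $F_a(i\theta)=G_{a1}(\theta)$. This function is even, and by definition $F_a(-i\theta)=P_a'(\theta)/2\pi$.
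\end{proof}

\begin{Prop}\label{prop:tba}
There are signed measures $\mu_k$ on $\Omega^k$, with $\mu_1=\mu$ and total variation $\|\mu_k\|\le C^k$, that have the following property. For $M\ge N_0$, the ground state of the chain with $M$ sites and inhomogeneities $-\eta_1,\dots,-\eta_M$ satisfies
\[
\log t(0)=\sum_{k\ge1}\int_{\Omega^k}\prod_{s=1}^Mr_\bx(i\eta_s)\,d\mu_k(\bx).
\]
\end{Prop}

\begin{proof}
Put $t_a=\tau_a/\prod_s\gamma_a(v+i\eta_s)$ and $R_a=\prod_sr_a(v+i\eta_s)$. These are meromorphic functions of period $i\Theta$, and $t_1=t$. Proposition \ref{prop:E8} becomes
\begin{equation}\label{eq:tsys}
t_a^+t_a^-=\prod_{b\sim a}t_b+R_a,
\end{equation}
where $|R_a|\le q^M$ on $|\re v|\le14$.

Say that a function has \emph{width} $j$ if it is holomorphic and equal to $1+O(e^{-\delta M})$ on $|\re v|\le j$. By theorem \ref{thm:ground}, $t_1$ has width $15$. We now solve \eqref{eq:tsys} node by node. The equations $a=1,\dots,5$ show in turn that $t_2,t_3,t_4,t_5$ and $t_6t_8$ have widths $14,13,12,11$ and $10$. The equation $a=8$ shows that $t_8^+t_8^-$ has width $11$, so $t_6^+t_6^-$ has width $9$. The equation $a=6$ then gives width $9$ to $t_7$, and $a=7$ gives width $8$ to $t_6$. Hence $t_8$ has width $8$ as well.

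All the logarithms $\ell_a=\log t_a$ are thus small, periodic and holomorphic on $|\re v|\le1$. By \eqref{eq:tsys},
\[
\ell^++\ell^--I\ell=\log(1+Re^{-I\ell}),
\]
where the right side is taken componentwise. Regard $\ell$ and $R$ as functions on $\Omega$ by setting $v=-i\theta$. Taking Fourier coefficients gives
\begin{equation}\label{eq:tba}
\ell=G*\log(1+Re^{-I\ell}).
\end{equation}

For small $R$, the right side is a contraction on a small ball of $C(\Omega)$, and its fixed point is a power series in $R$. By induction on $k$, the term of degree $k$ in $\ell_a(\theta)$ is the integral of $R(x_1)\cdots R(x_k)$ against a signed measure on $\Omega^k$, which may charge the diagonals. The total variations of these measures are bounded by the Taylor coefficients of the solution $y(z)$ of $y=-C\log(1-ze^{3y})$ with $y(0)=0$. This solution is analytic at $0$, so they grow at most exponentially.

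Let $\mu_k$ be the measure for $\ell_1(0)$. Then $\mu_1=\mu$ by lemma \ref{lem:kernel}. It remains to note that $R(x_1)\cdots R(x_k)=\prod_sr_\bx(i\eta_s)$.
\end{proof}

\section{The spectrum}\label{sec:spectrum}

In this section the chain has $N$ sites and is homogeneous, and $\sum_t$ denotes the sum over all its eigenvalues.

\subsection{The trace formula}

Define signed measures on $\Omega^k$ by
\[
\nu_{k,N}=\sum_{j=1}^k\frac{N^j}{j!}\sum_{\substack{k_1+\dots+k_j=k\\ k_1,\dots,k_j\ge1}}\mu_{k_1}\otimes\dots\otimes\mu_{k_j},
\]
and let $\nu_{0,N}$ be the unit mass on the empty configuration. Then $\|\nu_{k,N}\|\le(CN)^k$ and $\nu_{1,N}=N\mu$. For fixed $k$,
\begin{equation}\label{eq:nu}
\nu_{k,N}=\frac{N^k}{k!}\mu^{\otimes k}+O(N^{k-1}).
\end{equation}

A \emph{test function} is a map $\Psi(t)=\psi(t(i\eta_1),\dots,t(i\eta_d))$, where the $\eta_j$ are real and $\psi$ is a smooth function on $\mathbb R^d$ that vanishes near the origin. Since $|r_\bx(i\eta)|\le q^k$, a test function vanishes on $\cE_k$ for large $k$.

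\begin{Prop}\label{prop:trace}
For every test function $\Psi$ and every $K>0$,
\[
\sum_t\Psi(t)=\sum_{k\ge0}\int_{\Omega^k}\Psi(r_\bx)\,d\nu_{k,N}(\bx)+O(N^{-K}).
\]
\end{Prop}

\begin{proof}
We start with monomials. The trace of $\prod_{s=1}^MT(15+i\eta_s)$ is the partition function of an $N\times M$ torus. Reflect this torus in a diagonal, which leaves the weights unchanged. The trace becomes that of $T'(15)^N$, where $T'$ is the transfer matrix with $M$ sites and inhomogeneities $-\eta_s$. Both traces are normalised by the same factor $\prod_s\kappa(i\eta_s)^N$. Hence
\[
\sum_t\prod_{s=1}^Mt(i\eta_s)=\sum_{t'}t'(0)^N,
\]
where $t'$ runs over the at most $3^M$ eigenvalues of $T'$.

Choose an even integer $M_0=O(\log N)$ such that $M_0\ge N_0$ and $q^{kM_0}\|\nu_{k,N}\|\le2^{-k}$ for all $k$. For $M\ge M_0$, theorem \ref{thm:ground} bounds the terms on the right other than the ground state, and proposition \ref{prop:tba} evaluates that one. We obtain
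\begin{equation}\label{eq:mono}
\sum_t\prod_{s=1}^Mt(i\eta_s)=\sum_{k\ge0}\int\prod_{s=1}^Mr_\bx(i\eta_s)\,d\nu_{k,N}+O\big(3^M(1-\delta)^N\big),
\end{equation}
uniformly in $M$ and in the $\eta_s$.

Now consider a test function. All the values $t(i\eta)$ and $r_\bx(i\eta)$ lie in $[-2,2]$. By a partition of unity, we may assume that $\psi(y)$ vanishes for $|y_1|<\varepsilon$. On the cube $[-2,2]^d$, the function $\psi/y_1^{M_0}$ has $C^m$ norm at most $C_mN^A$ for every $m$, with $A$ independent of $m$. By Jackson's theorem there is a polynomial $Q$ of degree at most $\sqrt N$ such that
\[
\sup_{[-2,2]^d}|Q-\psi/y_1^{M_0}|=O(N^{-K}).
\]
Being bounded on the cube by a power of $N$, this polynomial has coefficients whose absolute values sum to at most $C^{\sqrt N}$.

Apply \eqref{eq:mono} to each monomial of $y_1^{M_0}Q$. The total error is at most $C^{\sqrt N}(1-\delta)^N$. Replacing $y_1^{M_0}Q$ by $\psi$ on both sides costs at most
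\[
O(N^{-K})\Big(\sum_tt(i\eta_1)^{M_0}+\sum_kq^{kM_0}\|\nu_{k,N}\|\Big).
\]
Here we used that $M_0$ is even. The second sum is at most $2$, and the first is bounded by \eqref{eq:mono}.
\end{proof}

\subsection{The eight particles}

The first theorem says that there is nothing beyond the eight particles.

\begin{Thm}\label{thm:complete}
Let $t_N$ be a low-lying sequence of eigenvalues, with $N\to\infty$. Then a subsequence converges uniformly on $\Sigma$ to a product $r_{a_1}(v-i\theta_1)\cdots r_{a_k}(v-i\theta_k)$. This applies in particular if $|t_N(0)|$ is bounded away from zero.
\end{Thm}

\begin{proof}
The zeros are bounded in number and stay at distance $\sigma/2$ from the boundary. By \eqref{eq:green}, $|t_N|$ is bounded above on $\Sigma$, and bounded below within $\sigma/4$ of the boundary. Proposition \ref{prop:inversion} then bounds $t_N$ on $|\re v|\le15+\sigma/4$. A subsequence therefore converges uniformly on $\Sigma$ to a function $t_*$. This function has modulus one on the boundary, so it is not zero.

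Restrict all functions to the circle $\re v=0$, which determines them. The set $\cE\cup\{0\}$ is compact for the uniform norm on this circle. If $t_*\notin\cE$, then finitely many evaluations separate $t_*$ from this set. So there is a test function $\Psi\ge0$ that vanishes on $\cE$ and has $\Psi(t_*)=1$. Proposition \ref{prop:trace} gives $\sum_t\Psi(t)\to0$, whereas $\Psi(t_N)\to1$. This is a contradiction.
\end{proof}

Fix a bound on the number of zeros. For large $N$, every eigenvalue $t$ that respects this bound is uniformly close to $\cE$. Let $r_{\bx(t)}$ be a nearest point of $\cE$. It has as many zeros as $t$, and the number and types of the particles in $\bx(t)$ do not depend on the choice. We call $t$ a \emph{$k$-particle eigenvalue} if it has at most $12k$ zeros and $\bx(t)\in\Omega^k$.

It is instructive to look first at infinite field. By appendix \ref{sec:ordered}, the paths with $H(a)=64$ consist of a single block
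\[
2,\qquad 22,\qquad 232\qquad\text{or}\qquad 2332
\]
in a background of height $1$. By the proof of theorem \ref{thm:ground}, there are thus $4N$ eigenvalues with four zeros, for any $p$ and large $N$. The next theorem shows that $2N$ of them belong to particle $1$ and $2N$ to particle $7$. In the same way, there are six blocks with $H(a)=96$, and they account for the $3N$ states of each of the particles $2$ and $8$.

\begin{Thm}\label{thm:exist}
For every $k$ and every continuous symmetric function $F$ on $\Omega^k$,
\[
\lim_{N\to\infty}\frac1{N^k}\sum_{k\text{-particle }t}F(\bx(t))=\frac1{k!}\int_{\Omega^k}F\,d\mu^{\otimes k}.
\]
In particular, every product $r_\bx$ is the uniform limit on $\Sigma$ of a sequence of eigenvalues $t_N$. For all large $N$ there are exactly $n_aN$ one-particle eigenvalues of type $a$.
\end{Thm}

\begin{proof}
The set $\cE_k$ is open and closed in the compact set $\cE\cup\{0\}$. Finitely many evaluations therefore map $\cE_k$ and its complement to disjoint compact sets. Choose a test function $\chi$ equal to $1$ near the first of these and to $0$ near the second.

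The eigenvalues with $\chi(t)\ne0$ are low-lying, by \eqref{eq:green}. Theorem \ref{thm:complete} then shows that, for large $N$, $\chi$ is exactly the indicator function of the $k$-particle eigenvalues.

Suppose that $F(\bx)$ is a polynomial in finitely many values of $r_\bx$ on the imaginary axis. The same polynomial defines $F(t)$ for any eigenvalue. Then $\chi F$ is a test function, and $F(t)-F(\bx(t))\to0$ uniformly on the $k$-particle eigenvalues. Proposition \ref{prop:trace} and equation \eqref{eq:nu} give the limit, first for $F=1$ and then for every such polynomial. These polynomials separate the points of $\cE_k$, so the Stone-Weierstrass theorem gives the general case. Every $r_\bx$ is a limit because $\mu$ has a positive density.

For the last assertion, replace $\cE_k$ by the set of translates of $r_a$, which is also open and closed. The number of corresponding eigenvalues is $N\mu(\{a\}\times\mathbb R/\Theta\mathbb Z)+O(N^{-1})$, which is $n_aN+O(N^{-1})$. Both this number and $n_aN$ are integers, so they are equal for large $N$.
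\end{proof}

The measure $N\mu=N\,dP_a/2\pi$ is the density of states of a free particle on a ring of $N$ sites, so each particle has multiplicity one. The interaction appears at the next order. By \eqref{eq:tba}, the density of $\mu_2$ off the diagonal is $-G_{1a}(\theta)(IG)_{ab}(\theta-\theta')$. The kernel $IG$ has Fourier coefficients $I(2\cosh k-I)^{-1}$. This is the form in which the $E_8$ scattering matrix enters the thermodynamic Bethe ansatz \cite{ZamADE}.

\subsection{The masses}

At the isotropic point, a particle $(a,\theta)$ has energy $-\log r_a(-i\theta)$. Its \emph{mass} $m_a$ is the minimum of this energy over $\theta$.

\begin{Coro}\label{coro:masses}
For every $0<p<1$,
\[
m_a=2\sum_{j\in\cJ_a}\log\frac{\vartheta_3(\pi j/60,p^{8/15})}{\vartheta_4(\pi j/60,p^{8/15})}.
\]
The ratio of the two largest moduli in the spectrum of $T(15)$ tends to $e^{m_1}$ as $N\to\infty$. As $p\to0$, the following statements hold.
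\begin{enumerate}
\item We have $m_a\sim8p^{8/15}\sum_{j\in\cJ_a}\cos(\pi j/30)$. These eight sums form a Perron-Frobenius vector of $E_8$, with ratios \eqref{eq:ratios}. In particular $m_7/m_1\to(1+\sqrt5)/2$.
\item For fixed real $\alpha$, a particle with $\theta=\Theta/2+30\alpha/\pi$ has energy $m_a\cosh\alpha+o(m_a)$ and momentum $m_a\sinh\alpha+o(m_a)$ modulo $2\pi$.
\item The free energy is $\log\kappa(0)=\mathrm{const}+A\,p^{16/15}+O(p^2)$, where
\[
A=8\Big(\cos\tfrac{5\pi}{30}+\cos\tfrac{9\pi}{30}+\cos\tfrac{13\pi}{30}-\cos\tfrac{7\pi}{30}-\cos\tfrac{11\pi}{30}\Big)>0 .
\]
The magnetic exponent is therefore $15$.
\end{enumerate}
\end{Coro}

\begin{proof}
The energy is $2\sum_{j\in\cJ_a}\cG(j+i\theta,0)$. By the reflection principle, $\cG(j+i\theta,0)$ decreases in $j\in[0,15]$ and in $\theta\in[0,\Theta/2]$. The minimum is thus reached at $\theta=\Theta/2$. The half-period identities for theta functions give
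\[
\langle j\rangle(v-i\Theta/2)=\prod_\pm\frac{\vartheta_4(\pi(j\pm v)/60,p^{8/15})}{\vartheta_3(\pi(j\pm v)/60,p^{8/15})},
\]
and the formula for $m_a$ follows. Every $\cJ_a$ contains an element at most $4$ and another at most $14$, so $m_1$ is the smallest mass. The statement on the gap then follows from theorems \ref{thm:ground}, \ref{thm:complete} and \ref{thm:exist}.

For $v$ in a bounded set, expanding the last display gives
\[
-\log r_a(v-i\Theta/2)=8p^{8/15}\cos\frac{\pi v}{30}\sum_{j\in\cJ_a}\cos\frac{\pi j}{30}+O(p^{16/15}).
\]
Inserting this in \eqref{eq:r} shows that the sums form a positive eigenvector of $I$ with eigenvalue $2\cos(\pi/30)$, which proves (1). Taking $v=-30i\alpha/\pi$ and $v=-15-30i\alpha/\pi$ proves (2).

Finally, $\log g(0)$ is analytic in $p^2$, and
\[
\log\phi(j)=\log\tan\frac{\pi j}{60}-4p^{16/15}\cos\frac{\pi j}{30}+O(p^{32/15}).
\]
Substituting in \eqref{eq:kappa} proves (3).
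\end{proof}

\section{Conclusion}

We summarise what has been proved. In any field, the dilute $A_3$ model has a unique ground state and a spectral gap. Its low-lying spectrum consists of the multi-particle states of exactly eight particles. Their dispersion relations are explicit, and in a weak field they become those of Zamolodchikov's $E_8$ theory. The link with the algebra is the truncation of fusion. The closure relation, which for an empty chain is an identity in the Ising fusion ring, yields the $E_8$ system of section \ref{sec:fusion}. The trace formula then converts its solution for one state into the entire low-lying spectrum.

Several questions remain. Our constants depend on $p$, so the limit $N\to\infty$ is taken before the limit $p\to0$. It would be interesting to control the regime where $Np^{8/15}$ is fixed, which interpolates between the eight particles and the Virasoro modules of the critical point. We have also not constructed the correlation functions of the limiting theory, and the corresponding statement for the nearest-neighbour Ising model is a separate problem of universality.

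The $E_8$ diagram entered mainly through proposition \ref{prop:E8}. We expect the same method to apply to the dilute $A_4$ and $A_6$ models, where $E_7$ and $E_6$ spectra are predicted \cite{BS}. Can the particles of every dilute $A_L$ model be read from the closure of its fusion hierarchy in this way?

\appendix

\section{The limit of infinite field}\label{sec:ordered}

The face operator becomes diagonal as $p\to1$ \cite{WPSN}. We need this limit in the following form.

\begin{Lem}\label{lem:ordered}
Let $w=e^{-\pi z/16}$. As $\Theta\to0$, locally uniformly in $z$,
\[
\W dcab(\Theta z)\longrightarrow\delta_{a,c}\,w^{H(d,a,b)-30},
\]
where $H(d,a,b)=H(b,a,d)$ is given by
\[
\begin{array}{c|cccccccccccc}
dab&111&112&212&121&122&123&222&223&323&232&233&333\\\hline
H&0&2&4&60&30&12&32&14&28&36&18&32
\end{array}
\]
\end{Lem}

\begin{proof}
For an integer $j$, let $\bar\jmath\in[0,32)$ be its residue. Put $y=e^{\pi/32\Theta}$ and $u=\Theta z$. Up to a common factor, which cancels in \eqref{eq:weights}, Jacobi's imaginary transformation gives
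\[
[j+u]\sim(-1)^{\lfloor j/32\rfloor}y^{\bar\jmath(32-\bar\jmath)}w^{\bar\jmath-16},\qquad [j+u]_4\sim y^{\bar\jmath(32-\bar\jmath)}w^{\bar\jmath-16}
\]
when $\bar\jmath\ne0$. In the same normalisation $[u]\to w^{-16}-w^{16}$ and $[u]_4\to w^{-16}+w^{16}$. In particular
\[
S_1\sim y^{-48},\qquad S_2\sim y^{64},\qquad S_3\sim y^{80}.
\]

The off-diagonal weights \eqref{w3}--\eqref{w5} are then $O(y^{-64})$. The first two weights in \eqref{eq:weights} tend to monomials, and so do the first terms of \eqref{w6} and \eqref{w7}. The second terms of these two weights tend to zero, except for the paths $111$, $121$ and $232$. In these three cases the two terms add up, respectively, to
\begin{align*}
w^2+(w^{-16}-w^{16})w^{-14}&=w^{-30},\\
w^{-2}-(w^{-16}-w^{16})w^{14}&=w^{30},\\
w^{-26}-(w^{-16}-w^{16})w^{-10}&=w^{6}.
\end{align*}
Collecting the exponents gives the table.
\end{proof}

\begin{thebibliography}{99}

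\bibitem{BS} M.~T. Batchelor and K.~A. Seaton, \emph{Excitations in the dilute $A_L$ lattice model: $E_6$, $E_7$ and $E_8$ mass spectra}, Nucl. Phys. B \textbf{520} (1998), 697.

\bibitem{Bax} R.~J. Baxter, \emph{Exactly solved models in statistical mechanics}, Academic Press, 1982.

\bibitem{BNW} V.~V. Bazhanov, B. Nienhuis and S.~O. Warnaar, \emph{Lattice Ising model in a field: $E_8$ scattering theory}, Phys. Lett. B \textbf{322} (1994), 198.

\bibitem{Bel} J. Bellet\^ete, \emph{Fusion rules for the Temperley-Lieb algebra and its dilute generalisation}, arXiv:1505.02112.

\bibitem{BSA} J. Bellet\^ete and Y. Saint-Aubin, \emph{The principal indecomposable modules of the dilute Temperley-Lieb algebra}, arXiv:1310.4791.

\bibitem{CGN} F. Camia, C. Garban and C.~M. Newman, \emph{The Ising magnetization exponent on $\mathbb Z^2$ is $1/15$}, Probab. Theory Related Fields \textbf{160} (2014), 175.

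\bibitem{CJN} F. Camia, J. Jiang and C.~M. Newman, \emph{Exponential decay for the near-critical scaling limit of the planar Ising model}, Comm. Pure Appl. Math. \textbf{73} (2020), 1371.

\bibitem{Coldea} R. Coldea et al., \emph{Quantum criticality in an Ising chain: experimental evidence for emergent $E_8$ symmetry}, Science \textbf{327} (2010), 177.

\bibitem{GN} U. Grimm and B. Nienhuis, \emph{Scaling limit of the Ising model in a field}, Phys. Rev. E \textbf{55} (1997), 5011.

\bibitem{Lus} M. L\"uscher, \emph{Volume dependence of the energy spectrum in massive quantum field theories. I}, Comm. Math. Phys. \textbf{104} (1986), 177.

\bibitem{MO} B.~M. McCoy and W.~P. Orrick, \emph{Single particle excitations in the lattice $E_8$ Ising model}, Phys. Lett. A \textbf{230} (1997), 24.

\bibitem{MP} A. Morin-Duchesne and P.~A. Pearce, \emph{Fusion hierarchies, $T$-systems and $Y$-systems for the dilute $A_2^{(2)}$ loop models}, arXiv:1905.07973.

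\bibitem{Roche} Ph. Roche, \emph{On the construction of integrable dilute ADE models}, Phys. Lett. B \textbf{285} (1992), 49.

\bibitem{Scott} J.~S. Scott, \emph{Grassmannians and cluster algebras}, Proc. London Math. Soc. \textbf{92} (2006), 345.

\bibitem{Suz} J. Suzuki, \emph{Quantum Jacobi-Trudi formula and $E_8$ structure in the Ising model in a field}, Nucl. Phys. B \textbf{528} (1998), 683.

\bibitem{WNS} S.~O. Warnaar, B. Nienhuis and K.~A. Seaton, \emph{New construction of solvable lattice models including an Ising model in a field}, Phys. Rev. Lett. \textbf{69} (1992), 710.

\bibitem{WPSN} S.~O. Warnaar, P.~A. Pearce, K.~A. Seaton and B. Nienhuis, \emph{Order parameters of the dilute A models}, J. Stat. Phys. \textbf{74} (1994), 469.

\bibitem{ZamE8} A.~B. Zamolodchikov, \emph{Integrals of motion and S-matrix of the (scaled) $T=T_c$ Ising model with magnetic field}, Int. J. Mod. Phys. A \textbf{4} (1989), 4235.

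\bibitem{ZamTBA} Al.~B. Zamolodchikov, \emph{Thermodynamic Bethe ansatz in relativistic models: scaling 3-state Potts and Lee-Yang models}, Nucl. Phys. B \textbf{342} (1990), 695.

\bibitem{ZamADE} Al.~B. Zamolodchikov, \emph{On the thermodynamic Bethe ansatz equations for reflectionless ADE scattering theories}, Phys. Lett. B \textbf{253} (1991), 391.

\bibitem{ZPG} Y.-K. Zhou, P.~A. Pearce and U. Grimm, \emph{Fusion of dilute $A_L$ lattice models}, Physica A \textbf{222} (1995), 261.

\end{thebibliography}

\end{document}
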